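\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\O{{\mathcal O}}
\def\calC{{\mathcal C}}
\def\calE{{\mathcal E}}
\def\calU{{\mathcal U}}
\def\vol{{\rm vol}}
\def\Sym{{\rm Sym}}
\def\GL{{\rm GL}}

\begin{document}

\title{The cubic forms of projective threefolds with Picard number three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rational ternary cubic forms occur as the intersection form $D\mapsto D^3$ of a smooth complex projective threefold with Picard number three. This solves over $\Q$ the rank three case of the realisation problem of Okonek and Van de Ven for projective threefolds. The answer depends on the invariants $a$ and $b$ of the form, normalised to be the coefficients in the Weierstrass equation $y^2=x^3+ax+b$. Forms with $a>0$ and $b\ge 0$ never occur, although the Hodge index theorem allows them. A form with $a=0$ and $b>0$ occurs precisely when it splits off a cube over $\Q$. Every other form allowed by the Hodge index theorem occurs on a simply connected threefold with $b_2=3$ and ample canonical class. In particular we obtain an explicit open set of ternary cubics such that no closed 6-manifold with one of these cup-product forms has the real cohomology algebra of a compact K\"ahler manifold.
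\end{abstract}

\maketitle

\section*{Introduction}

The main topological invariant of a simply connected closed oriented 6-manifold is the cubic form $D\mapsto D^3$ on its second cohomology. By the classification theorem of Wall \cite{Wall}, every rational cubic form arises in this way. Okonek and Van de Ven \cite{OV} raised the problem of deciding which forms arise from K\"ahler or projective threefolds. They gave examples with small second Betti number, and the problem was pursued by Schmitt \cite{Sch}. The first rank in which cubic forms have moduli over $\C$ is three, and this is the case that we study.

If $A$ is an ample class on a smooth projective threefold with Picard number three, then $A^3>0$ and the quadratic form $D\mapsto A\cdot D^2$ has signature $(1,2)$. We say that a real ternary cubic satisfies the \emph{index condition} if some vector $A$ has these two properties.

\medskip
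\noindent{\bf Motivating Question.} Which rational ternary cubics are the intersection forms of smooth projective threefolds with Picard number three? In particular, is the index condition sufficient?

\begin{rem}
The index condition is very weak. It excludes only the cones (forms which can be written in fewer than three variables) and the real products of a linear form with a semi-definite quadratic form. We know of no other restriction in the literature for arbitrary threefolds with Picard number three. Wilson showed in \cite{WilSC} that even his conjectural bounds on the curvature of K\"ahler moduli would exclude no further ternary cubics. More is known for Calabi--Yau threefolds: reducible forms are studied in \cite{KW}, and in \cite{WilTop} it is proved that a smooth ternary cubic with irreducible Hessian must have two real components, provided that the threefold contains no rigid non-movable surface of positive cube. Our question differs from the realisation problem for volume polynomials \cite{Huh}, where the given classes need not span the N\'eron--Severi space.
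\end{rem}

Recall that the ring of invariants of ternary cubics is generated by the Aronhold invariants, of degrees four and six (\cite{Dolg}, Chapter 3). We denote them by $a=a(F)$ and $b=b(F)$, normalised so that they take the values $a$ and $b$ on the form
$$x^3+axz^2+bz^3-y^2z.$$
Their signs are unchanged by real changes of coordinates and by real rescaling of $F$. All varieties will be defined over $\C$.

\begin{thm}\label{main}
A rational ternary cubic form $F$ is isomorphic over $\Q$ to the intersection form on $N^1(X)_\Q$, for some smooth projective threefold $X$ with Picard number three, if and only if none of the following holds.

{\rm (i)} $F$ is a cone, or is the product of a real linear form and a semi-definite quadratic form.

{\rm (ii)} $a>0$ and $b\ge 0$.

{\rm (iii)} $a=0$ and $b>0$, and $F$ is not isomorphic over $\Q$ to a form $f(x,y)+cz^3$.

\noindent When $X$ exists, it may be chosen simply connected, with $b_2(X)=3$ and with $K_X$ ample.
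\end{thm}

For instance, the plane cubics $y^2=x^3+x$ and $y^2=x^3+x+1$ do not occur, whilst $y^2=x^3-x$ and $y^2=x^3+x-1$ do. For the Hesse form $x^3+y^3+z^3-3kxyz$, the invariants are positive multiples of $-k(k^3+8)$ and $k^6-20k^3-8$, and so (ii) says that
$$-2<k\le 1-\sqrt3 .$$
At the endpoint $k=-2$ the answer is arithmetic. The forms $x^3+y^3+z^3+6xyz$ and $x^3+2y^3+4z^3+12xyz$ are equivalent over $\R$, but only the first occurs. They are the forms $\frac13{\rm Tr}(u^3)$ on the algebras $\Q[T]/(T^3-1)$ and $\Q[T]/(T^3-2)$ respectively.

The theorem concerns forms over $\Q$: we do not prescribe the integral lattice, the Pontryagin class or the third Betti number. The obstruction however is independent of all these, and has the following topological consequence.

\begin{cor}\label{top}
Let $M$ be a closed oriented 6-manifold with $b_2(M)=3$, whose cubic form has $a>0$ and $b\ge0$. Then the algebra $H^*(M,\R)$ is not isomorphic to that of any compact K\"ahler manifold. There are simply connected spin manifolds of this type with any given even third Betti number, and they all satisfy the index condition.
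\end{cor}

\section{Real ternary cubics and realisable forms}

We write $V=\R^3$, with its rational structure $V_\Q$, and use the notation of intersection numbers for the symmetric trilinear form associated with a cubic $F$ on $V$. Write $(a,b)\sim(a',b')$ if $(a',b')=(t^2a,t^3b)$ for some $t>0$. The class of $(a(F),b(F))$ depends only on the real equivalence class of $F$.

The curve $F=0$ is smooth if and only if $4a^3+27b^2\ne0$. Its real locus has one component when this number is positive and two when it is negative. An absolutely irreducible real cubic has a real inflexion point, and hence a real Weierstrass form. Such a cubic is therefore determined up to real equivalence by the class of $(a,b)$. The classes of $(-3,2)$, $(-3,-2)$ and $(0,0)$ correspond respectively to a node with real tangents, an isolated real node and a cusp. By completing the cube we see that, for $m_0\ne0$ and $c>0$, the form $m_0x^3+3m_1x^2z+3m_2xz^2+m_3z^3-cy^2z$ has
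\begin{equation}\label{weier}
(a,b)\sim\bigl(3(m_0m_2-m_1^2),\ m_0^2m_3-3m_0m_1m_2+2m_1^3\bigr).
\end{equation}

A real cubic which is reducible over $\C$ has a real linear factor. If it does not come under Theorem \ref{main}(i), it consists either of three non-concurrent real lines, or of a smooth conic with real points together with a line meeting it in two, one or no real points.

\begin{lem}\label{index}
The forms in Theorem \ref{main}{\rm (i)} do not satisfy the index condition.
\end{lem}

\begin{proof}
For a cone, all the forms $D\mapsto A\cdot D^2$ are degenerate. Otherwise we may write $F=xq$ with $q\ge0$, and $q$ is definite on the plane $x=0$ because $F$ is not a cone. If $F(A)>0$, then $x(A)>0$, and $A\cdot D^2=\frac13x(A)q(D)$ is positive definite on this plane.
\end{proof}

For cubics with one real component we shall use coordinates adapted to an ample class.

\begin{lem}\label{normal}
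Suppose that $4a^3+27b^2>0$, that $A^3>0$ and that $D\mapsto A\cdot D^2$ has signature $(1,2)$. Then there are real coordinates in which
\begin{equation}\label{nf}
F=x^3-z^3-3y^2(\alpha x+\beta z)+\gamma y^3
\end{equation}
and $A$ is a positive multiple of $(1,0,t)$, where $0<t<1$ and $\alpha+\beta t>0$. The invariants of the form \eqref{nf} are
\begin{equation}\label{nfinv}
a=27\alpha\beta,\qquad b=\tfrac{27}{4}\,(4\alpha^3-4\beta^3-\gamma^2).
\end{equation}
\end{lem}

\begin{proof}
Assume that $A^3=1$. On the plane $A^2\cdot v=0$ we have a Euclidean norm $|v|^2=-A\cdot v^2$, and
$$F(\xi A+v)=\xi^3-3\xi|v|^2+v^3.$$
Let $\kappa$ be the maximum of $v^3$ on the unit circle, attained at $v_1$, and let $v_2$ be a unit vector orthogonal to $v_1$. Then $v_1^2\cdot v_2=0$. In the basis $A,v_1,v_2$, the form therefore has no terms linear in the coordinate $y$ corresponding to $v_2$.

If $\kappa<2$, the real curve has points with $|\xi|<|v|$ and points with $|\xi|>|v|$, but none with $|\xi|=|v|$, and so it is disconnected. If $\kappa=2$, it is singular at $A+v_1$. Hence $\kappa>2$. The restriction of $F$ to the span of $A$ and $v_1$ then has one real and two non-real roots, and may be written as $x^3-z^3$. On this plane $A\cdot D^2$ has signature $(1,1)$, and so $xz>0$ and $x>z$ at $A$. Replacing $(x,z)$ by $(-z,-x)$ if necessary, we have $x>z>0$ at $A$. This gives the coordinates, and $\alpha+\beta t>0$ because $A\cdot v_2^2<0$.

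By considering weights for the diagonal torus, we see that $a=c_0\alpha\beta$ and $b=c_1\alpha^3+c_2\beta^3+c_3\gamma^2$ for some constants $c_i$. The substitution $(x,z)\mapsto(-z,-x)$ shows that $c_2=-c_1$. For $(\alpha,\beta,\gamma)=(\frac13,0,0)$ we have a Weierstrass form with $b=1$, and so $c_1=27$. The curve is singular for $(\alpha,\beta,\gamma)=(1,0,2)$ and $(1,-1,0)$, which gives in turn $c_3=-27/4$ and $c_0=27$.
\end{proof}

\begin{defn}
A rational cubic form is \emph{realisable} if it is isomorphic over $\Q$ to the form on $H^2(X,\Q)$, where $X$ is a simply connected smooth projective threefold for which $H^2(X,\Q)$ is spanned by divisor classes. We let $\calU$ denote the set of real ternary cubics having a neighbourhood in which every rational form is realisable.
\end{defn}

\begin{lem}\label{scale}
Any non-zero rational multiple of a realisable form is realisable, by a threefold with ample canonical class. The set $\calU$ is open and invariant under $\GL_3(\R)$.
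\end{lem}

\begin{proof}
Suppose that $X$ realises $F$. Let $X'\to X$ be the cyclic cover of degree $n\ge2$ branched over a smooth divisor $B\in|nL|$, with $L$ sufficiently ample. Then $K_{X'}$ is ample, as is the ramification divisor $R\cong B$. By the Lefschetz hyperplane theorem, $\pi_1(X')\cong\pi_1(B)\cong\pi_1(X)$, and $H^2(X',\Q)$ injects into $H^2(R,\Q)$. The Galois group fixes $R$ pointwise, and so it acts trivially on $H^2(X',\Q)$. Thus $H^2(X',\Q)=H^2(X,\Q)$, and $X'$ realises $nF$. The first claim follows, since $F\cong t^3F$ for all $t\in\Q^*$.

Clearly $\calU$ is open and invariant under $\GL_3(\Q)$. Given $F\in\calU$ and $g\in\GL_3(\R)$, we have $h^{-1}gF\in\calU$ for rational $h$ close to $g$, and so $gF\in\calU$.
\end{proof}

The proof of Theorem \ref{main} has three parts.

\smallskip
(1) In Section 2 we move an ample class along the line $y=0$ in the coordinates \eqref{nf}. An estimate for the volume produces a surface on $X$ whose class has $z<0$. When $a$ and $b$ are non-negative, the Hodge index theorem on this surface leaves at most one possible ray for its class, and none when $a>0$.

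(2) In Sections 3 and 4 we construct paths in $\calU$. It is not enough to approximate a given form, since nearby rational forms are in general inequivalent. We use Pfaffian threefolds in a sixfold: they have the same second cohomology as the sixfold, and their classes account, up to scale, for all the rational points of an open set.

(3) In Sections 5 and 6 we calculate two families of paths, which between them deal with all but four of the required real equivalence classes. The remaining four are treated directly in Section 7.

\section{The obstruction when the cubic has one real component}

The points $(1,0,0)$ and $(0,0,1)$ in the coordinates \eqref{nf} lie on the Hessian curve, and are exchanged by its Steinerian involution. The technique of carrying bigness from the ample cone to the Hessian curve, and of using this involution to locate the classes of surfaces, is due to Wilson \cite{WilTop} in the Calabi--Yau case. Bigness is obtained there from Proposition 4.1 of \cite{WilBd}. For arbitrary threefolds we use instead the following lemma, which is a simple instance of the principle that the higher cohomology of a big divisor is controlled by its restrictions to subvarieties (cf.\ \cite{Kur}). Recall that the volume is a continuous function on $N^1(X)_\R$, positive precisely on the open cone of big classes (\cite{Laz}, Section 2.2).

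\begin{lem}\label{volume}
Let $X$ be a smooth projective threefold, $A$ an ample real class and $D$ a big real class. If $D\cdot A\cdot E>0$ for every prime divisor $E$, then $\vol(D)\ge D^3$.
\end{lem}

\begin{proof}
The hypotheses are preserved on adding an ample class to $D$. By continuity and homogeneity we may therefore assume that $D$ is an effective integral divisor. The sheaf $\O_D$ has a finite filtration with quotients $\O_E(-G)$, where $E$ is a component of $D$ and $G$ is a divisor on $X$. The group $H^2(E,\O_E(kD-G))$ is dual to $H^0(E,\O_E(K_X+E+G-kD))$. This vanishes for $k\gg0$, since the line bundle then has negative degree with respect to $A$ on the integral surface $E$.

Hence $H^2(D,\O_D(kD))=0$ for $k\gg0$, and $H^2(X,\O_X((k-1)D))$ surjects onto $H^2(X,\O_X(kD))$. Thus $h^2(X,\O_X(kD))$ is bounded. The result follows from Riemann--Roch and the inequality $h^0\ge\chi-h^2$.
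\end{proof}

\begin{lem}\label{surface}
Let $X$ be a smooth projective threefold with Picard number three whose cubic form is \eqref{nf}, and suppose that $A=(1,0,t)$ is ample, where $0<t<1$. Then some prime divisor on $X$ has negative $z$-coordinate.
\end{lem}

\begin{proof}
Suppose not, and set $D_s=(1,0,s)$ for $0\le s\le t$. For any prime divisor $E=(x_0,y_0,z_0)$ we have
$$D_s\cdot A\cdot E=x_0-stz_0\ge x_0-t^2z_0=A^2\cdot E>0.$$
By Lemma \ref{volume}, either $\vol(D_s)=0$ or $\vol(D_s)\ge1-s^3\ge1-t^3$. The second alternative holds for $s=t$, and so by continuity it holds for all $s$. In particular $D_0=(1,0,0)$ is big. This is impossible, since the big cone is open and by assumption lies in the half-space $z\ge0$.
\end{proof}

\begin{prop}\label{obstruction}
The intersection form of a smooth projective threefold with Picard number three satisfies neither {\rm (ii)} nor {\rm (iii)} of Theorem \ref{main}.
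\end{prop}

\begin{proof}
Suppose that $a\ge0$ and $b\ge0$, and that they are not both zero. Then $4a^3+27b^2>0$, and we may apply Lemma \ref{normal} to an ample class. Since $\alpha\beta\ge0$ and $\alpha+\beta t>0$, both $\alpha$ and $\beta$ are non-negative. The condition $b\ge0$ now gives
$$\alpha\ge\beta\ge0,\qquad\alpha>0.$$

By Lemma \ref{surface}, a positive real multiple of the class of some prime divisor has the form $E=(-\xi,\eta,-1)$. Since $E\cdot(1,0,t)^2=t^2-\xi$ is positive, we have $\xi<1$. For $D=(x,y,z)$, we calculate that
$$E\cdot D^2=(z-\beta\eta y)^2+\bigl(-\xi x^2-2\alpha\eta xy+(\gamma\eta+\alpha\xi+\beta-\beta^2\eta^2)y^2\bigr).$$
By the Hodge index theorem on a resolution of the divisor, this quadratic form has at most one positive eigenvalue. The binary form in $x$ and $y$ is therefore negative semi-definite. In particular $\xi\ge0$ and
\begin{equation}\label{ineq}
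(\alpha^2-\beta^2\xi)\eta^2+\gamma\xi\eta+\xi(\alpha\xi+\beta)\le0 .
\end{equation}

Suppose that $\xi>0$. The left-hand side of \eqref{ineq} is a quadratic in $\eta$ with positive leading coefficient, and so its discriminant is non-negative. Thus $\gamma^2\xi\ge4(\alpha^2-\beta^2\xi)(\alpha\xi+\beta)$, which by \eqref{nfinv} is the inequality
$$b\,\xi+a\,(\alpha-\beta\xi^2)\le0 .$$
This is a contradiction, since $\xi$ and $\alpha-\beta\xi^2$ are both positive.

Hence $\xi=0$. Then \eqref{ineq} gives $\eta=0$, and semi-definiteness gives $\beta=0$. Therefore $a=0$, which rules out (ii). Moreover $E\cdot D^2=z^2$, so that $E$ is annihilated by the plane $z=0$, and $F$ is the direct sum of its restrictions to this plane and to the line $\R E$. The line is spanned by the class of a divisor, and the plane is defined by $E^2\cdot D=0$. Both are therefore rational, which rules out (iii).
\end{proof}

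\section{Pfaffian threefolds in a sixfold}

In this section $V$ may have any dimension. We let $\calC\subset V$ be a non-empty open convex cone.

\begin{defn}
An element $\Gamma\in\Sym^3V_\Q$ is a \emph{Pfaffian class} for $\calC$ if
$$3\Gamma=(M_1+\dots+M_n)^3-(M_1^3+\dots+M_n^3)$$
for some odd $n\ge7$ and some rational vectors $M_1,\dots,M_n\in\calC$.
\end{defn}

\begin{lem}\label{omega}
Let $A\in\calC$ be rational. Every neighbourhood of $A^3$ in $\Sym^3V$ contains a non-empty open convex set $\Omega$, all of whose rational points are Pfaffian classes for $\calC$. If a finite subgroup of $\GL(V_\Q)$ preserves $A$ and $\calC$, then $\Omega$ may be chosen invariant under it.
\end{lem}

\begin{proof}
Choose finitely many pairs of rational vectors $(B_k,v_k)$, with $B_k\in\calC$, such that the elements $B_kv_k^2$ span $\Sym^3V$. We may assume that the group permutes these pairs. For the $M_i$ we take three copies of $A/2$, together with the vectors
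$$\varepsilon B_k\pm t_{kj}v_k\qquad(j=1,\dots,4),$$
where $\varepsilon>0$ and the $t_{kj}$ are rational. The sum of the $M_i$ does not depend on the $t_{kj}$, and so
$$\Gamma=\Gamma_\varepsilon-2\varepsilon\sum_ks_kB_kv_k^2,\qquad s_k=t_{k1}^2+\dots+t_{k4}^2,$$
where $\Gamma_\varepsilon$ is rational and tends to $A^3$ as $\varepsilon\to0$.

Fix a small $\varepsilon$, and let $\Omega$ be the image under this surjective affine map of a box $0<s_k<\eta$, with $\eta$ so small that all the $M_i$ lie in $\calC$ and $\Omega$ lies in the given neighbourhood. The fibre over a rational point of $\Omega$ is a rational affine subspace meeting the open box, and so it contains a rational point of the box. Every positive rational number is a sum of four rational squares, and the lemma follows.
\end{proof}

Lefschetz theorems for skew-symmetric degeneracy loci were proved by Debarre \cite{Deb}. We need the fundamental group as well as the second cohomology, and so we give a direct argument. It uses the following theorem \cite{LazVB,Ok}: if $Z$ is the zero set of a section of an ample globally generated bundle of rank $e$ on a smooth projective variety $W$, then $\pi_i(W,Z)=0$ for $i\le\dim W-e$.

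\begin{prop}\label{pfaffian}
Let $Y$ be a simply connected smooth projective sixfold for which $H^2(Y,\Q)$ is spanned by divisor classes, and let $\Gamma$ be a Pfaffian class for the ample cone of $Y$. Then the cubic form $D\mapsto\Gamma\cdot D^3$ on $H^2(Y,\Q)$ is realisable.
\end{prop}

\begin{proof}
Multiplying $\Gamma$ by a cube, we may assume that the $M_i$ are very ample divisors. Let $\phi$ be a general skew-symmetric $n\times n$ matrix with entries $\phi_{ij}\in H^0(Y,\O_Y(M_i+M_j))$. By generic smoothness, the locus where $\phi$ has corank $c$ is empty or smooth of codimension $c(c-1)/2$. As $n$ is odd, the corank is everywhere one or three. Let $X$ be the locus where it is three.

We first compare the cohomology of $X$ and $Y$. Let $\phi'$ be obtained from $\phi$ by deleting the last row and column. It is a general skew form on $\calE=\bigoplus_{i<n}\O_Y(-M_i)$, and the last row of $\phi$ defines a map $r:\calE\to\O_Y(M_n)$. Let $W$ be the ample divisor defined by the Pfaffian of $\phi'$. The corank of $\phi'$ is four on a finite set $\Sigma$, and two on the smooth variety $W\setminus\Sigma$. At any point, the corank of $\phi$ is one more than that of $\phi'$ if $r$ vanishes on $\ker\phi'$, and one less otherwise. Thus $\Sigma\subset X\subset W$. Moreover $r$ vanishes on $\ker\phi'$ at the points of $X\setminus\Sigma$, and at no other points of $W$.

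In the bundle of lines in $\calE$, consider
$$Q=\{(p,[v])\ :\ \phi'(p)v=0,\ r(p)v\ne0\}.$$
The equation $\phi'(p)v=0$ imposes $n-2$ independent linear conditions on $\phi'$. By generic smoothness, $Q$ is smooth of pure dimension six. It is also affine, since $\calE^*(M_n)$ is ample and so $r=0$ is an ample divisor on the projective bundle. Hence $H_j(Q,\Z)=0$ for $j>6$.

The part of $Q$ over $\Sigma$ is a disjoint union of closed submanifolds isomorphic to $\C^3$, and its complement $Q^0$ is a bundle of affine lines over $W\setminus X$. By the Thom isomorphism, $H_j(Q,Q^0;\Z)=0$ for $j\ne6$. It follows that $H_j(W\setminus X,\Z)=0$ for $j>6$. Now $Y\setminus W$ is affine, and we have exact sequences
$$H_j(Y\setminus W,\Z)\to H_j(Y\setminus X,\Z)\to H_{j-2}(W\setminus X,\Z).$$
Thus $H_j(Y\setminus X,\Z)=0$ for $j\ge9$, and by duality $H^i(Y,X;\Z)=0$ for $i\le3$. So $X$ is a non-empty connected threefold, and $H^2(Y,\Z)\cong H^2(X,\Z)$.

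For the fundamental group, let $W'$ and $X'$ be the intersections of $W$ and $X$ with a general very ample divisor on $Y$. This divisor misses $\Sigma$, and so $W'$ is a smooth fourfold, simply connected by the Lefschetz hyperplane theorem. On $W'$, the surface $X'$ is the zero set of the section $r$ of the rank two bundle $(\ker\phi')^*(M_n)$. This bundle is a quotient of the restriction of $\calE^*(M_n)$, and so is ample and globally generated. By the theorem quoted above, $\pi_1(X')\cong\pi_1(W')$, and hence $\pi_1(X)\cong\pi_1(X')$ is trivial.

Finally, set $M=\sum M_i$. The Buchsbaum--Eisenbud resolution \cite{BE} of $\O_X$ is
$$0\to\O_Y(-2M)\to\bigoplus_i\O_Y(-M-M_i)\to\bigoplus_i\O_Y(-M+M_i)\to\O_Y.$$
Hence ${\rm ch}(\O_X)=2e^{-M}(\sinh M-\sum\sinh M_i)$. The leading term shows that $X$ has class $\Gamma$.
\end{proof}

\section{Paths of cubic forms from toric varieties}

We return to the case $V=\R^3$. Our sixfolds will be complete intersections in toric varieties, described in terms of their weights.

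\begin{defn}
A \emph{configuration} consists of a list $w_1,\dots,w_{n+3}$ of vectors lying in an open half-space of $V$, and a non-empty open convex cone $\calC$, such that:

(a) $\calC$ meets no cone spanned by two of the $w_i$;

(b) the list contains seven copies of each member of a rational basis $h_0,h_1,h_2$, and $\calC$ lies in the cone spanned by this basis.
\end{defn}

Let $\psi$ be the density of the push-forward of Lebesgue measure under the map $\R^{n+3}_{\ge0}\to V$ given by $(t_i)\mapsto\sum t_iw_i$. For $D\in\calC$, the fibres $\Delta(D)$ of this map are simple $n$-dimensional polytopes with a common normal fan. Up to a constant factor $\psi(D)$ is the volume of $\Delta(D)$, and so on $\calC$ it is a homogeneous polynomial of degree $n$. We regard $P\in\Sym^nV$ as a differential operator with constant coefficients, and write $\langle P\rangle$ for the result of applying it to this polynomial. In calculations we shall use the elementary fact that the derivative $\partial_{w_i}\psi$, in the sense of distributions, is the corresponding measure for the list with $w_i$ omitted.

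Given $L_1,\dots,L_{n-6}\in V$, we define a linear map $\Phi$ from $\Sym^3V$ to the space of cubic forms on $V$ by
$$\Phi(\Gamma)(D)=\langle L_1\cdots L_{n-6}\,\Gamma\,D^3\rangle .$$

\begin{lem}\label{toric}
If the $L_j$ lie in $\calC$, then $\Phi$ is an isomorphism. If moreover the $w_i$ and $L_j$ are rational, then $\Phi$ is rational, and $\Phi(\Gamma)$ is realisable for every Pfaffian class $\Gamma$ for $\calC$.
\end{lem}

\begin{proof}
Let $R$ be the quotient of the symmetric algebra on $V$ by the annihilator of the volume polynomial. This is the cohomology algebra of the simple polytope $\Delta(D)$. It satisfies Poincar\'e duality, and its ideal of relations is generated by the products of distinct members $w_i$ of the list for which the facets $t_i=0$ have empty intersection \cite{Tim}. By (b), any three of these facets meet, and so $R_3=\Sym^3V$. The mixed hard Lefschetz theorem for simple polytopes, which need not be rational, says that multiplication by $L_1\cdots L_{n-6}$ is an isomorphism $R_3\to R_{n-3}$ (see \cite{Tim} and Section 4 of \cite{Cat}; the unmixed theorem is due to McMullen \cite{McM}). This proves the first claim.

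In the rational case we rescale the remaining $w_i$ so that they lie in the lattice spanned by $h_0,h_1,h_2$. This multiplies $\psi$ by a positive rational number, which is harmless by Lemma \ref{scale}. The projective toric variety $T$ of $\Delta(D)$ is the geometric quotient of an open subset of $\C^{n+3}$ by $(\C^*)^3$, acting with weights $w_i$ (\cite{CLS}, Chapter 14). The rational points of $\calC$ are ample classes on $T$, and up to a fixed positive rational factor the numbers $\langle P\rangle$ are intersection numbers on $T$.

Let $T^0\subset T$ be the open set where none of the three groups of seven coordinates given by (b) vanishes identically. It is the total space of a sum of line bundles over $(\P^6)^3$, and its complement has codimension at least seven. The intersection $Y$ of general members of very ample multiples of the $L_j$ is therefore a smooth projective sixfold contained in $T^0$. For a general hyperplane section $Z'$ of a smooth connected quasi-projective variety $Z$, we have $\pi_i(Z,Z')=0$ for $i<\dim Z$ (\cite{GM}, Part II, Section 5.1). Applying this repeatedly, starting from $T^0$, we see that $Y$ is simply connected and $H^2(Y,\Q)=V_\Q$. The result now follows from Proposition \ref{pfaffian} and Lemma \ref{scale}.
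\end{proof}

\begin{prop}\label{paths}
Suppose that the vectors $w_i$ of a configuration depend continuously on a parameter $s$ in a compact interval, with $\calC$ and $h_0,h_1,h_2$ fixed, and that they are rational for a dense set of $s$. Let $L_1,\dots,L_{n-6}\in\overline\calC$ depend continuously on $s$, and let $A\in\overline\calC$ be a fixed rational vector. Then the path of cubic forms
$$F_s(D)=\langle L_1\cdots L_{n-6}\,A^3D^3\rangle$$
is a uniform limit of continuous paths in $\calU$.

If a finite subgroup of $\GL(V_\Q)$ preserves $A$ and $\calC$, and for each $s$ permutes the $w_i$ and the $L_j$, then the approximating paths may be chosen to consist of invariant forms.
\end{prop}

\begin{proof}
Adding a small invariant rational vector of $\calC$ to $A$ and to each $L_j$, we may assume that they all lie in $\calC$. The corresponding maps $\Phi_s$ depend continuously on $s$, and are isomorphisms by Lemma \ref{toric}. Choose an invariant set $\Omega$ close to $A^3$ as in Lemma \ref{omega}. Being convex, it contains an invariant point $\Gamma$, and the path $\Phi_s(\Gamma)$ is uniformly close to $F_s$.

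Fix $s$. We can choose a nearby rational configuration from the family, and nearby rational vectors $L_j$, for which the corresponding isomorphism $\Phi'$ satisfies $(\Phi')^{-1}\Phi_s(\Gamma)\in\Omega$. Then $\Phi'(\Omega)$ is an open neighbourhood of $\Phi_s(\Gamma)$. Its rational points are images of rational points of $\Omega$, and so are realisable by Lemma \ref{toric}. Thus $\Phi_s(\Gamma)\in\calU$.
\end{proof}

\section{The cubics with triangular symmetry}

We first consider the forms
$$G_N=x^3-3x(y^2+z^2)+N(y^3-3yz^2).$$
Suppose that a cubic is invariant under the permutations of a basis $h_0,h_1,h_2$, and set $p=h_0\cdot h_1\cdot h_2$, $q=h_0^2\cdot h_1$ and $r=h_0^3$. For $A=h_0+h_1+h_2$ and $v=2h_0-h_1-h_2$, we have
$$A^3=3(r+6q+2p),\qquad A\cdot v^2=-6(p-r),\qquad v^3=6(r-3q+2p).$$
If $A^3>0$ and $p>r$, then on rescaling the basis $A,\ v,\ \sqrt3(h_1-h_2)$ we see that the cubic is equivalent over $\R$ to $G_N$, where
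\begin{equation}\label{N}
N=\frac{(r-3q+2p)\,(r+6q+2p)^{1/2}}{\sqrt2\,(p-r)^{3/2}} .
\end{equation}

\begin{prop}\label{first}
The form $G_N$ lies in $\calU$ for every $N\ge1$.
\end{prop}

\begin{proof}
For $0\le t<1$, set $\delta=t/(1+t)$. We take the list consisting of seven copies of each $h_i$, together with the three vectors
$$e_i=h_i-\delta(h_j+h_k),\qquad\{i,j,k\}=\{0,1,2\},$$
and let $\calC$ be the open cone spanned by the $h_i$. The sum of the coordinates is positive on each vector, since $\delta<1/2$. For any two of the vectors, some coordinate is non-positive on both. We therefore have a configuration, with $n=21$. For the $L_j$ we take five copies of each $h_i$, and we take $A=h_0+h_1+h_2$.

For $i+j+k=6$, write $[ijk]=\langle(h_0h_1h_2)^5h_0^ih_1^jh_2^k\rangle$, which is symmetric in the indices. If we omit $e_0$ and all the copies of $h_0$ from the list, the remaining vectors have non-positive first coordinate, and so the corresponding measure vanishes on $\calC$. Hence
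$$[ijk]=\delta\bigl([i-1,j+1,k]+[i-1,j,k+1]\bigr)\qquad\hbox{for }i\ge3 .$$
The number $[222]$ is the density for the list $e_0,e_1,e_2$, whose cone contains $\calC$, and so it is positive. Dividing throughout by this number, we obtain $[222]=1$ and
$$[321]=t,\quad[330]=[420]=t^2,\quad[411]=2\delta t,$$
$$[510]=\delta(t^2+2\delta t),\quad[600]=2\delta\,[510].$$
Expanding $A^3$, we find that the cubic in Proposition \ref{paths} has
\begin{align*}
p&=3[411]+18[321]+6[222],\\
q&=[510]+4[420]+3[411]+3[330]+13[321]+3[222],\\
r&=[600]+6[510]+6[420]+6[411]+2[330]+6[321].
\end{align*}
Each symbol other than $[222]$ lies between $0$ and $t$, and so $r\le3[411]+24t<p$. Thus \eqref{N} defines a continuous function of $t\in[0,1)$. At $t=0$ we have $(p,q,r)=(6,3,0)$ and $N=\sqrt{5/8}<1$.

At $t=1$ the above expressions for the symbols are all equal to $1$. The derivatives there of $[321]$, $[330]$, $[420]$, $[411]$, $[510]$, $[600]$ are respectively $1$, $2$, $2$, $\frac32$, $\frac94$, $\frac{11}4$. So $p$, $q$, $r$ all take the value $27$, with derivatives $\frac{90}4$, $\frac{135}4$, $\frac{189}4$. To first order in $1-t$ we therefore have
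$$p-r=\tfrac{99}{4}(1-t),\qquad r-3q+2p=9(1-t),$$
and so $N\to+\infty$ as $t\to1$.

Given $N_0\ge1$, choose an interval $[0,t_0]$ with $N>N_0$ at $t_0$. By Proposition \ref{paths}, there are arbitrarily close paths of symmetric forms in $\calU$. On a sufficiently close path the function \eqref{N} is defined and continuous, and takes the value $N_0$. Hence $G_{N_0}\in\calU$, by Lemma \ref{scale}.
\end{proof}

\begin{cor}\label{firstcor}
The set $\calU$ contains the forms defining three non-concurrent real lines, those defining a smooth conic and a line which meet in two real points, and the irreducible nodal cubics with real tangents at the node. It also contains all forms with $a<0$, $b>0$ and $4a^3+27b^2>0$.
\end{cor}

\begin{proof}
With $w=y+iz$, we have $G_2=x^3+w^3+\bar w^3-3xw\bar w$, a product of three independent real linear forms. So $xyz\in\calU$. As $\calU$ is open, it contains $xyz+\varepsilon x^3$ and $xyz+\varepsilon(x^3+y^3)$ for small $\varepsilon$. Each of the first three types in the statement is a single real equivalence class, and we have now found a representative of each.

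For $N>2$, we use $u=x+Ny$ as a coordinate in place of $x$. Then
$$G_N=-N(N^2-4)y^3+3(N^2-1)y^2u-3Nyu^2+u^3-3z^2u,$$
and \eqref{weier} gives $(a,b)\sim(-3(2N^2+1),\ N^4+10N^2-2)$. The ratio $b^2/|a|^3$ tends to $4/27$ as $N\to2$ and to infinity as $N\to\infty$. It therefore takes every value greater than $4/27$, which proves the last claim.
\end{proof}

\section{The cubics with two real components or with $b<0$}

The classes of non-zero pairs $(a,b)$ form a circle. Those for which $b<0$ or $4a^3+27b^2<0$ make up an open arc $J$, running from the class of $(-3,2)$, through those of $(-1,0)$, $(-3,-2)$ and $(0,-1)$, to the class of $(1,0)$. This last point lies on the boundary of the region excluded by Proposition \ref{obstruction}, and so the next result shows that the obstruction is sharp there. Geometrically, the forms used in the proof come from extracting two divisors over a curve with negative normal bundle.

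\begin{prop}\label{second}
Every absolutely irreducible real cubic whose invariants lie in $J$ belongs to $\calU$.
\end{prop}

\begin{proof}
We use coordinates $(x,s_1,s_2)$ on $V$, and fix a rational number $\lambda$ with $6/7<\lambda<1$. The list consists of seven copies of each of
$$h_0=(1,0,0),\qquad h_1=(1,1,\lambda),\qquad h_2=(1,\lambda,1),$$
together with $(0,-1,0)$ and $(0,0,-1)$. The linear form $3x-s_1-s_2$ is positive on all these vectors. Let
$$\calC=\{\lambda s_1<s_2<\lambda x,\ \ \lambda s_2<s_1<\lambda x\}.$$
A cone spanned by two of the vectors lies in one of the planes $x=0$, $s_i=0$, $s_i=\lambda s_j$, $s_i=\lambda x$, $s_i=x$, or in the half-space $s_1\ge\lambda x$, and so does not meet $\calC$. If $D=p_0h_0+p_1h_1+p_2h_2$ lies in $\calC$, then
$$p_1=\frac{s_1-\lambda s_2}{1-\lambda^2},\qquad p_2=\frac{s_2-\lambda s_1}{1-\lambda^2},\qquad p_0=x-\frac{s_1+s_2}{1+\lambda}$$
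are all positive. We therefore have a configuration, with $n=20$.

Let $d>1/6$ be a real parameter. For the $L_j$ we take six copies of $h_1+dh_0$, six copies of $h_2+dh_0$ and two copies of $h_0$, and we take $A=h_0$. These all lie in $\overline\calC$, since $\lambda(1+d)>1$. We now calculate the cubic $F$ of Proposition \ref{paths}.

Omitting five copies of $h_0$ from the list, we find that on $\calC$
$$\partial_{h_0}^5\psi=\frac{x^{15}}{15!}-\iint_R(x-u_1-u_2)\,\frac{u_1^6u_2^6}{6!\,6!}\,du_1du_2 .$$
Here $R$ is the part of the positive quadrant where $u_1+\lambda u_2<s_1$ or $\lambda u_1+u_2<s_2$. It is the union of two triangles, which have common vertices $(0,0)$ and $(p_1,p_2)$, and whose third vertices are $(s_2/\lambda,0)$ and $(0,s_1/\lambda)$.

Let $I_{ij}$ be the integral of $(x-u_1-u_2)u_1^iu_2^j/(i!\,j!)$ over $R$, and let $I'_{ij}$ be that of $u_1^iu_2^j/(i!\,j!)$. Then $\partial_{h_0}I_{ij}=I'_{ij}$ and $\partial_{h_0}I'_{ij}=0$. Moving $D$ in the direction $h_1$ increases $x$ and $p_1$ equally, and so on translating $u_1$ we see that $\partial_{h_1}$ lowers a positive index $i$ by one in both integrals. Similarly $\partial_{h_2}$ lowers $j$. The remaining twelve operators therefore send $I_{66}$ to $I_{00}+6d(I'_{10}+I'_{01})$. With $\nu=6d-1>0$, this gives
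$$F=(1+d)^{12}x^3-6\iint_R\bigl(x+\nu(u_1+u_2)\bigr)\,du_1du_2 .$$

Set $\theta=2\lambda/(1+\lambda)$, and define coordinates $\sigma,y$ by $s_2/\lambda=\sigma+y$ and $s_1/\lambda=\sigma-y$. Then $p_1+p_2=\theta\sigma$ and $p_2-p_1=\theta y/(1-\theta)$. Evaluating the integrand at the centroids of the two triangles, we see that six times the integral is
$$(\sigma+y)p_2\bigl(3x+\nu(\sigma+y+\theta\sigma)\bigr)+(\sigma-y)p_1\bigl(3x+\nu(\sigma-y+\theta\sigma)\bigr).$$
Hence
$$F=(1+d)^{12}x^3-3\theta x\sigma^2-\theta(1+\theta)\nu\sigma^3-\frac{3\theta}{1-\theta}\,(x+\nu\sigma)y^2 .$$
In terms of the coordinate $z=x+\nu\sigma$, this becomes
$$\frac{\nu^2}{\theta}F=\tau x^3+3(1-\theta)x^2z+3\theta xz^2-(1+\theta)z^3-cy^2z,$$
where $c>0$ and $\tau=(1+d)^{12}\nu^2/\theta-2+\theta$. As $d$ increases from $1/6$, the number $\tau$ increases from $\theta-2$ to infinity. We may therefore write $\tau=(1-\theta)^2\omega$ and take any $\omega>0$ as the parameter. The cubic is then absolutely irreducible, and by \eqref{weier}
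\begin{equation}\label{arc}
(a,b)\sim\bigl(3(\theta\omega-1),\ 2-3\theta\omega-(1-\theta^2)\omega^2\bigr).
\end{equation}

The path \eqref{arc} avoids the closed quadrant $a\ge0$, $b\ge0$, and so its image in the circle lies in the complementary open arc, which contains $J$. As $\omega\to0$, it tends to the class of $(-3,2)$. If we fix $\omega$ and let $\lambda\to1$, it tends to the class of $(3(\omega-1),2-3\omega)$, which in turn tends to the class of $(1,0)$ as $\omega\to\infty$. Given a point of $J$, we can therefore choose $\lambda$ and a compact interval of values of $\omega$ so that the two ends of the path lie strictly on opposite sides of this point.

These properties persist under small perturbations of the path, as does absolute irreducibility. By Proposition \ref{paths} and the intermediate value theorem, $\calU$ contains an absolutely irreducible cubic whose invariants represent the given point. All such cubics are equivalent over $\R$, and the result follows from Lemma \ref{scale}.
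\end{proof}

\section{The remaining cases and the topological consequences}

Four real equivalence classes remain, and we obtain them by blowing up. Blowing up a point adds a summand $z^3$ to the cubic form. If $E$ is the exceptional divisor over a smooth curve $C$ with normal bundle $N_C$, then for classes $D$ pulled back from the original threefold we have $D^2\cdot E=0$, $D\cdot E^2=-D\cdot C$ and $E^3=-\deg N_C$.

\begin{prop}\label{rest}
A rational ternary cubic $F$ is realisable in each of the following cases.

{\rm (a)} $F=f(x,y)+cz^3$ over $\Q$, and $b>0$.

{\rm (b)} $F$ defines a cuspidal cubic.

{\rm (c)} $F$ defines a smooth conic and a tangent line.

{\rm (d)} $F$ defines a smooth conic with real points and a line containing none of them.
\end{prop}

\begin{proof}
(a) Over $\R$ we can write $F$ in the form \eqref{nf} with $\beta=0$. By \eqref{nfinv}, the condition $b>0$ then says that $f$ has three distinct real roots. Such binary cubics form a single orbit under $\GL_2(\R)$.

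On $Y=\P^3\times\P^3$, the map sending $\Gamma$ to the form $\Gamma\cdot D^3$ is a rational isomorphism from $\Sym^3H^2(Y,\R)$ to the space of binary cubics. If $A$ is the class of bidegree $(1,1)$, it sends $A^3$ to $(x+y)(x^2+8xy+y^2)$, which has three distinct real roots. By Lemma \ref{omega} and Proposition \ref{pfaffian}, all rational forms in some non-empty open subset of the orbit are realisable. As $\GL_2(\Q)$ is dense in $\GL_2(\R)$, so are all rational forms in the orbit. We now realise $f/c$, blow up a point and apply Lemma \ref{scale}.

(b) The cusp, the inflexion point and their tangents are rational. Hence $F$ is isomorphic over $\Q$ to a multiple of $x^3+3y^2z$, which is the form of $\P^2\times\P^1$ blown up at a point.

(c) The line and the point of contact are rational. Thus $F\cong x(xz+cy^2)$, and by rescaling $x$ and $z$ we see that all such forms are isomorphic over $\Q$. Take a general divisor of bidegree $(3,1)$ in $\P^3\times\P^1$, and blow up a smooth conic in one of the smooth cubic surface fibres. Its normal bundle has degree zero, and the resulting form is $x^3+9x^2z-6xy^2$, which is of the required type.

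(d) The line is rational. Up to a rational multiple we may therefore write $F=x^3-3x(d_1y^2+d_2z^2)$, with $d_1,d_2$ positive even integers. Choose an even square $e\ge3\max(d_1,d_2)$, and set $k_i=(e-d_i)/2\ge d_i$. Let $C_1,C_2\subset\P^4$ be disjoint smooth complete intersection curves, of types $(d_i,k_i,k_i)$. Since $e\ge k_1+k_2$, the ideal sheaf of their union is globally generated after twisting by $\O(e)$. A general hypersurface of degree $e$ containing them is then smooth. Away from the curves this is Bertini's theorem, and along them it holds because a general section of a globally generated rank three bundle on a curve has no zeros.

The canonical bundles of the hypersurface and of the $C_i$ are all restrictions of $\O(e-5)$, and so the normal bundles of the $C_i$ in the hypersurface have degree zero. Blowing up both curves, we obtain the form
$$ex^3-3x(d_1k_1^2y^2+d_2k_2^2z^2).$$
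As $e$ is a square, this is isomorphic over $\Q$ to $eF$, and we apply Lemma \ref{scale}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The forms in (i), (ii) and (iii) do not occur, by Lemma \ref{index} and Proposition \ref{obstruction}. Conversely, let $F$ be a rational form satisfying none of these conditions. By Lemma \ref{scale}, it is enough to show that $F$ is realisable.

If $F$ is reducible over $\C$, it is of one of the four types listed before Lemma \ref{index}. These are covered by Corollary \ref{firstcor} and Proposition \ref{rest}(c),(d). Suppose then that $F$ is absolutely irreducible. If $b<0$ or $4a^3+27b^2<0$, we apply Proposition \ref{second}. Otherwise $b\ge0$ and $4a^3+27b^2\ge0$, and $a\le0$ because (ii) fails. If $a<0$, then $F$ either has a node with real tangents or is smooth with $b>0$, and Corollary \ref{firstcor} applies. If $a=b=0$, we use Proposition \ref{rest}(b). If $a=0$ and $b>0$, then Proposition \ref{rest}(a) applies because (iii) fails.
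\end{proof}

\begin{proof}[Proof of Corollary \ref{top}]
Suppose that $X$ is a compact K\"ahler manifold with the same real cohomology algebra as $M$. Then $X$ is a threefold with $b_2(X)=3$, and its cubic form has $a>0$ and $b\ge0$. In particular the cubic is smooth. If $h^{2,0}(X)\ne0$, then $h^{2,0}(X)=1$, and for reasons of type the cubic vanishes on the plane $H^{2,0}\oplus H^{0,2}$, which is impossible. So $h^{2,0}(X)=0$. By the theorems of Kodaira and Lefschetz, $X$ is then projective with Picard number three, contradicting Theorem \ref{main}.

Given any integral symmetric trilinear form whose values are all divisible by six, and any even $b_3\ge0$, Theorem 5 of \cite{Wall} provides a simply connected spin 6-manifold with these invariants and with $p_1=0$. We may apply this to a suitable multiple of any rational cubic with $a>0$ and $b\ge0$. Finally, by \eqref{nfinv} every such cubic is equivalent over $\R$ to a form \eqref{nf} with $\alpha\ge\beta>0$ and $\gamma=0$. The vector $(1,0,\frac12)$ then shows that it satisfies the index condition.
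\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} D.A. Buchsbaum and D. Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. {\bf 99} (1977), 447--485.

\bibitem{Cat} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008); arXiv:0707.1352.

\bibitem{CLS} D.A. Cox, J.B. Little and H.K. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics 124, Amer. Math. Soc., 2011.

\bibitem{Deb} O. Debarre, \emph{Lefschetz theorems for degeneracy loci}, Bull. Soc. Math. France {\bf 128} (2000), 283--308.

\bibitem{Dolg} I.V. Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{Huh} J. Huh, \emph{Volume polynomials}, arXiv:2601.13249.

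\bibitem{KW} A. Kanazawa and P.M.H. Wilson, \emph{Trilinear forms and Chern classes of Calabi--Yau threefolds}, Osaka J. Math. {\bf 51} (2014); arXiv:1201.3266.

\bibitem{Kur} A. K\"uronya, \emph{Positivity on subvarieties and vanishing of higher cohomology}, Ann. Inst. Fourier {\bf 63} (2013), 1717--1737.

\bibitem{LazVB} R. Lazarsfeld, \emph{Some applications of the theory of positive vector bundles}, in Complete intersections (Acireale, 1983), Lecture Notes in Math. 1092, Springer, 1984, 29--61.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{McM} P. McMullen, \emph{On simple polytopes}, Invent. Math. {\bf 113} (1993), 419--444.

\bibitem{Ok} C. Okonek, \emph{Barth--Lefschetz theorems for singular spaces}, J. Reine Angew. Math. {\bf 374} (1987), 24--38.

\bibitem{OV} C. Okonek and A. Van de Ven, \emph{Cubic forms and complex 3-folds}, Enseign. Math. {\bf 41} (1995), 297--333.

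\bibitem{Sch} A. Schmitt, \emph{Quaternary cubic forms and projective algebraic threefolds}, Enseign. Math. {\bf 43} (1997), 253--270.

\bibitem{Wall} C.T.C. Wall, \emph{Classification problems in differential topology V. On certain 6-manifolds}, Invent. Math. {\bf 1} (1966), 355--374.

\bibitem{WilSC} P.M.H. Wilson, \emph{Sectional curvatures of K\"ahler moduli}, Math. Ann. {\bf 330} (2004), 631--664.

\bibitem{WilBd} P.M.H. Wilson, \emph{Boundedness questions for Calabi--Yau threefolds}, J. Algebraic Geom. {\bf 30} (2021); arXiv:1706.01268.

\bibitem{WilTop} P.M.H. Wilson, \emph{The topology of Calabi--Yau threefolds with Picard number three}, arXiv:2202.05202.

\end{thebibliography}

\end{document}
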